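\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand\FF{\mathcal{F}}
\newcommand\CC{\mathcal{C}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\mn{\medskip\noindent}

\title{The Contact Process on Arbitrary Graphs:\\ When Is the Critical Value Positive?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a graph with unbounded degrees the contact process may survive for every positive birth rate. Whether it does has so far been decided one model at a time. We give a necessary and sufficient condition that is valid on every infinite, connected, locally finite graph. Let $t_n$ be the number of subtrees with $n$ vertices that contain the root, and let $\gamma=\liminf t_n^{1/n}$. We show that the critical values for global and local survival satisfy $1/\gamma\le\lambda_1\le\lambda_2\le C\gamma^{-c}$ with absolute constants. Thus the two critical values vanish together, and they do so exactly when the number of subtrees grows superexponentially. On trees, planar graphs and other sparse graphs the criterion can be stated in terms of average degrees, with upper and lower bounds that are best possible up to constants. We also bound the expected survival time on an arbitrary finite graph from both sides. As an application, a critical Galton--Watson tree conditioned to survive has a positive critical value if and only if its offspring variance is finite.
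\end{abstract}

\section{Introduction}

In the contact process each vertex of a graph is occupied or vacant. A particle dies at rate 1 and gives birth onto each vacant neighbor at rate $\lambda$. The model is due to Harris \cite{Har}, and Liggett's book \cite{Lig99} is the standard reference. Throughout, $G$ is a connected, locally finite simple graph with a root $o$, and $\xi_t$ is the set of occupied vertices at time $t$ when $\xi_0=\{o\}$. Following Pemantle \cite{Pem}, let
\begin{align*}
\lambda_1&=\inf\{\lambda: P(\xi_t\ne\emptyset\text{ for all }t)>0\},\\
\lambda_2&=\inf\{\lambda: \liminf_{t\to\infty}P(o\in\xi_t)>0\}.
\end{align*}
An infinite graph contains a ray, so $\lambda_1\le\lambda_2\le2$ by one-dimensional results \cite{HL,DG}. If the degrees are at most $d$ then $\lambda_1\ge1/d$.

When the degrees are unbounded, the first question is whether there is an epidemic threshold at all, that is, whether $\lambda_1>0$. Pemantle found Galton--Watson trees on which there is none. The mechanism is that a vertex of degree $n$ keeps the process alive for a time exponential in $\lambda^2n$. Berger, Borgs, Chayes and Saberi \cite{BBCS} and Chatterjee and Durrett \cite{CD} used it to show that power law random graphs have no threshold. On supercritical Galton--Watson trees the answer is complete: by Huang and Durrett \cite{HDgw} and Bhamidi, Nam, Nguyen and Sly \cite{BNNS}, $\lambda_1>0$ if and only if the offspring distribution has an exponential moment.

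For general graphs only one-sided conditions have been available. M\'enard and Singh \cite{MS} gave a sufficient condition for $\lambda_1>0$ and verified it for random geometric graphs and Delaunay triangulations. Jahnel, L\"uchtrath and M\"onch treated a class of one-dimensional networks in \cite{JLM1}. In \cite{JLM2} they showed that the contact process threshold vanishes if the bond percolation threshold does.

Our main result answers the question on every graph. A \emph{subtree} is a subgraph that is a tree. It need not be an induced subgraph. Let $t_n$ be the number of subtrees that have $n$ vertices and contain $o$, and put
$$\gamma=\liminf_{n\to\infty}t_n^{1/n}.$$
Here and below $c$ and $C$ are positive absolute constants whose values may change.

\begin{theorem}\label{main}
On every infinite graph
$$1/\gamma\le\lambda_1\le\lambda_2\le C\gamma^{-c}.$$
In particular, the statements $\lambda_1>0$, $\lambda_2>0$ and $\gamma<\infty$ are equivalent.
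\end{theorem}

\noindent
No symmetry, randomness or sparsity is assumed. The first inequality is the easy one, and most of the paper is devoted to the last. One consequence is that $\lambda_2\le C\lambda_1^c$ on every graph. Another is that $\lambda_2\le Cp_c^{\,c}$, where $p_c$ is the bond percolation threshold. This holds because counting self-avoiding paths gives $p_c\ge1/\gamma$.

On sparse graphs the criterion is simpler and the bounds are sharp. Call $G$ \emph{$\kappa$-sparse}, where $\kappa\ge1$, if every subgraph with $m$ vertices has at most $\kappa m$ edges. Trees are 1-sparse and planar graphs are 3-sparse. Let
$$D=\liminf_{n\to\infty}\ \max\Big\{\frac1n\sum_{v\in S}\deg v:\ S\text{ is connected},\ o\in S,\ |S|=n\Big\}.$$

\begin{theorem}\label{sparse}
On every infinite $\kappa$-sparse graph
$$\frac1{eD}\le\lambda_1\le\lambda_2\le C\sqrt{\frac{\kappa\log D}{D}},$$
where both bounds are read as $0$ if $D=\infty$.
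\end{theorem}

\noindent
The lower bound has the right order on regular trees \cite{Pem}. Huang and Durrett \cite{HDper} proved that $\lambda_2\sim\sqrt{(\log n)/2n}$ on the tree whose offspring numbers alternate between $1$ and $n$. That tree has $D\sim n/2$. So their example has the largest $\lambda_2$ of all trees with the same $D$, up to a constant factor.

Some sparsity is needed in Theorem \ref{sparse}. Attach complete graphs $K_1,K_2,\dots$ along a ray, with distance $g_m$ between $K_m$ and $K_{m+1}$. If $g_m\sim m^{3/2}$ then $D=\infty$ but $\gamma=1$. If $g_m\sim m\sqrt{\log m}$ then $\gamma=\infty$, although every connected set $S\ni o$ has only $O(|S|)$ neighbors.

The next result is an example of how the criterion is used. It should be compared with the exponential moment needed for supercritical trees.

\begin{theorem}\label{kesten}
Let $G$ be a critical Galton--Watson tree conditioned to survive. If the offspring variance is finite then $\lambda_1>0$ almost surely. If it is infinite then $\lambda_1=\lambda_2=0$ almost surely.
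\end{theorem}

The exponent $c$ that our proof gives in Theorem \ref{main} is small. Regular trees show that it cannot exceed $1/2$. We leave two questions open.

\mn
{\bf Problem 1.} {\it Is $\lambda_2\le C\gamma^{-1/2}$ on every infinite graph?}

\mn
{\bf Problem 2.} {\it Find a combinatorial quantity that determines $\lambda_1$ up to an absolute constant factor on every graph.}

\subsection{The survival time on finite graphs}

Let $\tau=\inf\{t:\xi_t=\emptyset\}$ and let $Z(x)=\sum_{n\ge1}t_nx^{n-1}$.

\begin{theorem}\label{time}
On every graph, finite or infinite, and for every $0<\lambda\le1/2$,
$$\tfrac12\,Z(\lambda^C)^c\le E\tau\le Z(\lambda).$$
\end{theorem}

\noindent
By additivity, the expected survival time starting from all sites occupied lies between the maximum and the sum of $E\tau$ over the choices of the root. So Theorem \ref{time} decides which sequences of finite networks have an epidemic threshold. If $G_N$ has $N$ vertices, then the following are equivalent:
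\begin{itemize}
\item for some $\lambda>0$, the expected survival time on $G_N$ is at most polynomial in $N$;
\item for some $K$ and all $n$ and $N$, the graph $G_N$ has at most $N^KK^n$ subtrees with $n$ vertices.
\end{itemize}

Sections \ref{sec:ub} and \ref{sec:l1} prove the extinction results. They also show that if there are many subtrees, then some connected set $S$ has a large neighborhood, in a sense made precise in Lemma \ref{count}. In Section \ref{sec:stars} we organize this neighborhood into stars, which may share leaves. We then have to show that the lifetimes of the stars multiply, with a loss of only a power of $\lambda$ for each vertex of $S$.

A product rule of this kind underlies the strong disorder renormalization of Hooyberghs, Igl\'oi and Vanderzande \cite{HIV}. Schapira and Valesin \cite{SV} proved one for $\lambda$ above the critical value of $\ZZ$, with a loss that is polynomial in the size of the graph at each multiplication. Here $\lambda$ is small, and the stars can have any sizes and any spacing. We list them along a tour of $S$ in Section \ref{sec:ign}, and in Section \ref{sec:line} we compare the process with an oriented percolation model whose columns have unequal parameters. Section \ref{sec:l2} completes the survival proofs and Section \ref{sec:gw} proves Theorem \ref{kesten}.

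We use the graphical representation. Each vertex has death marks at rate 1, and each directed edge has arrows at rate $\lambda$. A vertex $v$ is in $\xi_t$ if a path with finitely many arrows and no death mark leads from $(o,0)$ to $(v,t)$. The marks and arrows up to time $t$ generate $\FF_t$.

\section{Upper bound on the survival time}\label{sec:ub}

\subsection{A growing tree}

We dominate the contact process by forbidding a particle to die before its children. On trees, this device is used in \cite{BNNS}. The resulting reversible chain is a rooted version of the uniform model studied by Puha \cite{Puha}.

\begin{lemma}\label{delay}
If $\liminf_n nt_n\lambda^{n-1}=0$, then $\tau<\infty$ almost surely and $E\tau\le Z(\lambda)$.
\end{lemma}

\begin{proof}
Define a subtree $T_t$ with $T_0=\{o\}$ as follows. An arrow from $u\in T_t$ to $v\notin T_t$ adds $v$ as a child of $u$. A death mark at a vertex with no children removes that vertex. All other arrows and marks are ignored. Each transition preserves the inclusion $\xi_t\subset T_t$.

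Fix $n$, suppress births when there are $n$ vertices, and add a jump from $\emptyset$ to $\{o\}$ at rate 1. This gives a finite irreducible chain. It is reversible with respect to $\pi(\emptyset)=1$ and $\pi(T)=\lambda^{|T|-1}$, where $|T|$ is the number of vertices. Hence, starting from $\{o\}$, the expected time spent in $T$ before reaching $\emptyset$ is $\lambda^{|T|-1}$.

Each visit to size $n$ has mean length at least $1/n$. So $T_t$ reaches size $n$ before $\emptyset$ with probability at most $nt_n\lambda^{n-1}$. The expected time until it reaches one of the two is at most $Z(\lambda)$. Now let $n\to\infty$ along a subsequence on which $nt_n\lambda^{n-1}\to0$.
\end{proof}

The hypothesis holds whenever $Z(\lambda)<\infty$. This proves the upper bound in Theorem \ref{time}.

\subsection{Counting subtrees}

Let $d_S(u)$ be the number of neighbors of $u$ in $S$. For $p>0$ and finite $S$, put
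$$W_p(S)=\sum_{u\in G}\log\big(1+p\,d_S(u)\big).$$
The proof of the next lemma is a variant of the usual percolation bound on the number of lattice animals \cite[Section 4.2]{Gri}.

\begin{lemma}\label{count}
If $t_n>0$, there is a connected set $S\ni o$ with $|S|=n$ and $W_p(S)\ge\log(t_np^{n-1})$.
\end{lemma}

\begin{proof}
Take independent exponential variables $X_u$ of rate 1 for the vertices and $X_{vu}$ of rate $p$ for the directed edges. Call $v\to u$ open if $X_{vu}<X_u$. Let $T$ be a subtree rooted at $o$ with vertex set $S$, where $|S|=n$. For each $u\ne o$, consider the minimum of $X_u$ and the $X_{vu}$ with $v\in S$. Let $A_T$ be the event that this minimum comes from the parent of $u$ for every $u\in S\setminus\{o\}$, and equals $X_u$ for every $u\notin S$. Then
$$P(A_T)=p^{n-1}\prod_{u\ne o}\frac1{1+p\,d_S(u)}\ge p^{n-1}e^{-W_p(S)}.$$
On $A_T$, the set reached from $o$ by open edges is $S$, and the minima then determine $T$. So these $t_n$ events are disjoint, and one of them has probability at most $1/t_n$.
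\end{proof}

\section{Lower bound on $\lambda_1$}\label{sec:l1}

If $\lambda\gamma<1$ then Lemma \ref{delay} applies. Hence $\lambda_1\ge1/\gamma$. Since $W_p(S)\le p\sum_{v\in S}\deg v$, Lemma \ref{count} gives $\gamma\le e^{pD}/p$. When $D<\infty$ we take $p=1/D$ and get $\gamma\le eD$. This proves the lower bounds in Theorems \ref{main} and \ref{sparse}.

\section{Lower bound on survival time on stars}\label{sec:stars}

From now until the end of Section \ref{sec:l2}, $0<\lambda\le1/2$. A vertex $u$ with many neighbors in $S$ contributes about $\log d_S(u)$ to $W_p(S)$. Disjoint stars cannot account for this, so we allow a leaf to serve several centers.

Let $R_1=\lceil e^{168}\rceil$ and $k_0=R_1^4\lambda^{-8}$. A \emph{class} is either the number $1$ or a power of two that is at least $k_0$. A \emph{star system} on a finite set $S$ consists of
\begin{itemize}
\item a set of \emph{hubs} in $S$ and a disjoint set of \emph{leaves} in $G$, each with a class;
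\item for each hub $v$, a set $U_v$ of $n_v$ leaves that are adjacent to $v$ and have the class of $v$.
\end{itemize}
A leaf of class $k$ may belong to at most $k$ of the sets $U_v$. For a hub of class $k$ let
$$\mu_v=\begin{cases}\lambda^2n_v&k=1,\\ n_v(\log k)/k&k>1,\end{cases}\qquad m_v=c_0\mu_v-C_0\log(2k).$$
The absolute constants $c_0\le1/(20R_1)$ and $C_0$ will be fixed in Lemma \ref{slot}. We require that $m_v\ge2$ for every hub, and call $M=\sum_vm_v$ the \emph{mass} of the system. Discarding the hubs with $m_v<2$ from a system lowers the sum by at most $2|S|$.

\begin{lemma}\label{system}
Let $p=\lambda^2/(8k_0^2)$. Every finite set $S$ carries a star system with $M\ge cW_p(S)-C|S|$.
\end{lemma}

\begin{proof}
Independently for each $v\in S$, make $v$ a hub of class 1 with probability $1/4$, and a hub of class $k>1$ with probability $1/k$. Each vertex is then a non-hub with probability at least $1/2$. The expected total of the terms $C_0\log(2k)$ is at most $C|S|$.

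Suppose $1\le d_S(u)<8k_0^2$. If $u$ is not a hub and is adjacent to a hub of class 1, assign it to one such hub. This happens with probability at least $1/8$, and it adds $\lambda^2\ge p\,d_S(u)$ to $\sum_v\mu_v$.

Suppose $d_S(u)\ge8k_0^2$. Choose the class $k$ with $2k^2\le d_S(u)<8k^2$. The number of hubs of class $k$ adjacent to $u$ is binomial with mean at least $2k$. By Chebyshev's inequality it is at least $k$ with probability at least $1/2$. If this happens and $u$ is not a hub, assign $u$ to exactly $k$ of these hubs. This adds $\log k\ge c\log(1+d_S(u))$ to $\sum_v\mu_v$.

Thus $E\sum_vm_v\ge cW_p(S)-C|S|$. Take an outcome at least this large and discard the hubs with $m_v<2$.
\end{proof}

We now say what it means for a star to be alive. For class $k$ define $\Delta$, $K$ and $\alpha$ by
$$\Delta=1/R_1,\ K=1\quad\text{if }k=1,\qquad \Delta=1/\lceil k^{1/4}\rceil,\ K=8\lambda\Delta k\quad\text{if }k>1,\qquad \alpha=\lambda\Delta/20.$$
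The choice of $k_0$ and the condition $m_v\ge2$ imply
\begin{equation}\label{params}
\log(1/\Delta)\ge168,\qquad \alpha n_v\ge1,\qquad\text{and}\qquad \lambda^2\Delta^2k\ge k^{1/4}/4\ \text{ if }k>1.
\end{equation}

The intervals $[j\Delta,(j+1)\Delta]$ are the \emph{slots} of the class. Every integer time is an endpoint of a slot. A leaf is \emph{crowded} in a slot if it receives arrows from more than $K$ of its hubs. A leaf $u\in U_v$ is \emph{charged by $v$} at the end of a slot if, during that slot, it had no death mark, was not crowded, and received an arrow from $v$ while $v$ was occupied. A charged leaf is occupied, and is charged by at most $K$ hubs. The hub $v$ is \emph{lit} at the end of a slot if at least $\alpha n_v$ leaves are then charged by it.

We will use the following form of Chernoff's bound. Let $\zeta_u$ be independent indicators with means at most $\epsilon<1$. Let $(V_v)$ be a finite family of finite sets, with each $u$ in at most $L$ of them. Then
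\begin{equation}\label{chern}
P\Big(\sum_{u\in V_v}\zeta_u\ge a_v\text{ for all }v\Big)\le\exp\Big(-\frac1L\sum_v\big(a_v\log(1/\epsilon)-|V_v|\big)\Big).
\end{equation}
Indeed, if $u$ is in $j\le L$ of the sets, Jensen's inequality gives $E\epsilon^{-j\zeta_u/L}\le(E\epsilon^{-\zeta_u})^{j/L}\le e^{j/L}$. Multiply over $u$ and use Markov's inequality.

\begin{lemma}\label{slot}
The constants $c_0,C_0$ can be chosen so that the following holds. Fix a class and a slot $[s,s+\Delta]$, and condition on $\FF_s$.
\begin{enumerate}
\item[(i)] For each hub $v$ of this class that is lit at time $s$, there is an event $F_v$ outside of which $v$ is occupied at some time in the slot and is lit at its end.
\item[(ii)] For each hub $v$ of this class, there is an event $F_v'$ outside of which $v$ is lit at the end of the slot, provided it is occupied throughout the slot.
\end{enumerate}
These events do not involve death marks at other hubs. For any set $B$ of such hubs, each of $\bigcap_{v\in B}F_v$ and $\bigcap_{v\in B}F_v'$ has probability at most $\prod_{v\in B}\Delta e^{-m_v}$.
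\end{lemma}

\begin{proof}
All marks and arrows below are those in the slot. For (i), choose a set $I_v$ of $\lceil\alpha n_v\rceil$ leaves charged by $v$ at time $s$. Let $J_v$ be the set of leaves in $U_v$ that receive an arrow from $v$. Let $V_v$ consist of $I_v$ and the members of $J_v$ that are not crowded.

Consider a switch that starts off. It is turned on by arrows to $v$ from those leaves of $I_v$ that have no death mark, and it is turned off by death marks at $v$. Let $O_v$ be the set of times at which it is on. Then $v$ is occupied during $O_v$. Define $F_v$ to be the union of three events.
\begin{enumerate}
\item[(a)] $|J_v|\le40\alpha n_v$, and at least $\alpha n_v/2$ leaves of $V_v$ have a death mark.
\item[(b)] At least $\alpha n_v$ leaves of $U_v$ are crowded.
\item[(c)] Either $|J_v|>40\alpha n_v$, or both of the following hold: fewer than $\alpha n_v/2$ leaves of $I_v$ have a death mark, and fewer than $3\alpha n_v$ leaves of $U_v$ receive an arrow from $v$ during $O_v$.
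\end{enumerate}
If none of them occurs, then at least $3\alpha n_v$ leaves receive an arrow during $O_v$. Fewer than $\alpha n_v$ of these are crowded, and fewer than $\alpha n_v/2$ of the others have a death mark. So $O_v\ne\emptyset$ and $v$ is lit.

We claim that, for each of the three types and each $B'\subset B$, the probability that the type occurs at every $v\in B'$ is at most
\begin{equation}\label{type}
\prod_{v\in B'}Ce^{-c\mu_v}.
\end{equation}

For (a), condition on the arrows. We may assume that $|V_v|\le42\alpha n_v$ for all $v\in B'$. Each leaf is in at most $2K$ of these sets and has a death mark with probability at most $\Delta$. By \eqref{params} and \eqref{chern}, the probability is at most
$$\exp\Big(-\sum_{v\in B'}\frac{\alpha n_v}{8K}\log(1/\Delta)\Big).$$
This gives \eqref{type}, since $\alpha/K=\lambda/(20R_1)$ if $k=1$ and $\alpha/K=1/(160k)$ if $k>1$.

Type (b) is impossible if $k=1$. If $k>1$, the leaves are crowded independently, each with probability at most $(e/8)^K\le e^{-K}$. Apply \eqref{chern} to the sets $U_v$ with $L=k$. The bound is $\exp(-(\alpha K-1)\sum_{v\in B'}n_v/k)$, and $\alpha K-1\ge\log k$ by \eqref{params}.

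For (c), condition on the death marks at the leaves. The events for different hubs are then independent. The variable $|J_v|$ is binomial with mean at most $20\alpha n_v$, so it exceeds $40\alpha n_v$ with probability at most $e^{-c\alpha n_v}$. In the other case the switch is turned on at rate $r\ge\lambda\alpha n_v/2$. Let $Y_t$ be the time it has spent off after $t$ units of time. Let $f_t=4$ if it is then off and $f_t=1$ if it is on. Applying the generator shows that $f_t\exp(rY_t/2-3t)$ is a supermartingale. Hence
$$P(|O_v|<\Delta/2)\le4e^3e^{-r\Delta/4}.$$
Given $O_v$ with $|O_v|\ge\Delta/2$, the leaves receive arrows during $O_v$ independently, each with probability at least $\lambda\Delta/4=5\alpha$. So fewer than $3\alpha n_v$ do so with probability at most $e^{-c\alpha n_v}$. Altogether (c) has probability at most $C\exp(-c\lambda^2\Delta^2n_v)$, and \eqref{type} follows from \eqref{params}.

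If $F_v$ occurs for all $v\in B$, then $B$ can be split into three sets, one for each type. There are $3^{|B|}$ splittings. For each of them, bound the probability by the geometric mean of the three bounds \eqref{type}. The total is at most $\prod_{v\in B}Ce^{-c\mu_v}$. This is at most $\prod_{v\in B}\Delta e^{-m_v}$ if $c_0$ is small and $C_0$ is large.

For (ii), use the same events with $I_v=\emptyset$ and with $O_v$ equal to the whole slot.
\end{proof}

\section{Ignition and pushing}\label{sec:ign}

We now observe the process at integer times. We need to know that lit hubs stay lit, that a lit hub becomes occupied, and that an occupied hub ignites its star.

\begin{lemma}\label{ignite}
Let $t$ be an integer and let $B$ be a set of hubs, of any classes. Condition on $\FF_t$.
\begin{enumerate}
\item[(i)] If all of $B$ is lit at time $t$, then $P(\text{none is lit at }t+1)\le\prod_{v\in B}e^{-m_v}$.
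\item[(ii)] If all of $B$ is lit at time $t$, then $P(\text{none is occupied at }t+1)\le(4/5)^{|B|}$.
\item[(iii)] If all of $B$ is occupied at time $t$, then $P(\text{none is lit at }t+1)\le(4/5)^{|B|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) During $[t,t+1]$, ignore all arrows except those between a hub and its own leaves. This can only reduce the sets of charged leaves, and the proof of Lemma \ref{slot} still applies. Different classes now evolve independently, so we may assume that $B$ lies in one class. Specify for each $v\in B$ the first slot at whose end it is not lit. There are $\Delta^{-|B|}$ choices. Applying Lemma \ref{slot}(i) to the slots in order shows that each choice has probability at most $\prod_{v\in B}\Delta e^{-m_v}$.

(ii) The hub $v$ is occupied at time $t+1$ unless it has a death mark in $[t,t+1]$ or $F_v$ occurs in the first slot. The event $\bigcap_{v\in B'}F_v$ is independent of the death marks on $B\setminus B'$. Since $m_v\ge2$, the probability is at most
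$$\sum_{B'\subset B}e^{-2|B'|}(1-e^{-1})^{|B\setminus B'|}\le(4/5)^{|B|}.$$

(iii) Argue as in (ii), using the events $F_v'$ for the last slot.
\end{proof}

Let $S\ni o$ be a connected set of $n$ vertices with a star system. Our next task is to arrange the stars in a line. A \emph{site} is either a vertex of $S$ or a symbol $v^*$, where $v$ is a hub. A vertex is \emph{on} if it is occupied, and $v^*$ is on if $v$ is lit. No hub is lit at time 0. If any site is on, the process is alive.

Fix a spanning tree of $S$ rooted at $o$. If $v$ has children $v_1,\dots,v_j$, define a list of sites recursively by
$$\sigma(v)=\big(v,\ v^*,\ v,\ \sigma(v_1),\dots,\sigma(v_j),\ v\big),$$
leaving out the second and third entries if $v$ is not a hub. We call $\sigma(o)=(x_0,\dots,x_{N-1})$ the \emph{chain} of $S$. It has $x_0=o$ and $N\le4n$. Each $v^*$ occurs once and each vertex occurs at most three times. Two consecutive entries that are both vertices are equal, adjacent, or siblings. We also count the one-term list $(o)$ as a chain.

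For sets $A,B$ of positions, let $e(A,B)$ be the number of pairs $(i,j)\in A\times B$ with $|i-j|=1$. Given $q$, put $\delta_i=1-q$ if $x_i$ is a vertex and $\delta_i=e^{-m_v/8}$ if $x_i=v^*$. Let
$$\Phi(A,B)=(1-q)^{e(A,B)}\prod_{i\in A\cap B}\delta_i.$$

\begin{lemma}\label{push}
There is an absolute constant $c_1\le1/25$ such that the following holds with $q=c_1\lambda^2$. If the positions in $A$ are on at the integer time $t$, then for every $B$
$$P(\text{no position in $B$ is on at time }t+1\mid\FF_t)\le\Phi(A,B)^2.$$
\end{lemma}

\begin{proof}
Call the probability $\rho$. Sort the pairs $(i,j)\in A\times B$ with $|i-j|\le1$ into four types, according to whether each of $x_i$ and $x_j$ is a star or a vertex. For the star-to-star pairs, Lemma \ref{ignite}(i) gives $\rho\le\prod\delta_i^8$, the product being over the stars in $A\cap B$. We claim that if one of the other three types has $\ell$ pairs, then
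\begin{equation}\label{pairs}
\rho\le e^{-c\lambda^2\ell}.
\end{equation}
The lemma follows by taking the geometric mean of the four bounds. For the two mixed types, \eqref{pairs} follows from Lemma \ref{ignite}(ii) and (iii), since each hub is in at most two pairs of a given type.

It remains to treat the vertex-to-vertex pairs. They are of three kinds: equal or adjacent vertices, siblings at even depth, and siblings at odd depth. Each vertex is in at most 15 pairs. So we can choose at least $\ell/90$ pairs, all of one kind, no two of which have a vertex in common.

For the first kind, the target is occupied at time $t+1$ if neither end has a death mark and, when the ends differ, there is an arrow from the source to the target. These events are independent and have probability at least $c\lambda$.

For siblings, group the chosen pairs by their parent $w$. By parity, $w$ is not an end of any chosen pair. Hence different groups use different marks and arrows. Suppose a group has $j$ pairs, and $j'$ of them have no death mark at either end in $[t,t+1]$. The sources of these $j'$ pairs send arrows to $w$ at total rate $r=\lambda j'$, and $w$ sends arrows to their targets at the same rate.

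If $j'>0$, divide $[t,t+1]$ into $\lceil r\rceil$ equal intervals. In each of them, with probability at least $c\min(1,r^2)$, there is no death mark at $w$, an arrow into $w$ in the first half, and an arrow out of $w$ in the second half. One such interval is enough to make a target occupied at time $t+1$. So the group fails with probability at most
$$e^{-c\min(r,r^2)}\le e^{-c\lambda^2j'}.$$
Since $j'$ is Binomial$(j,e^{-2})$, averaging gives $e^{-c\lambda^2j}$. Multiplying over the groups proves \eqref{pairs}.
\end{proof}

We fix this value of $q$. Note that $\delta_i\le1-q$ for every $i$.

\section{Survival on a line}\label{sec:line}

We associate with a chain a percolation model on a rectangle in $\ZZ^2$. The columns are the positions of the chain and the rows are times.
\begin{itemize}
\item The vertical bond from $(i,t)$ to $(i,t+1)$ is open with probability $1-\delta_i$. It can be used only upward.
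\item If $i+t$ is even and $t$ is not the top row, there is a horizontal bond between $(i,t)$ and $(i+1,t)$. It is open with probability $q$ and can be used in both directions.
\end{itemize}
The bonds are independent, and each is open with probability at least $q$.

\subsection{The product rule}

\begin{lemma}\label{line}
If the rectangle has $N$ columns and rows $0,\dots,T$, then
$$P(\text{no open path from the bottom row to the top row})\le Tq^{-6N}\prod_i\delta_i.$$
\end{lemma}

\begin{proof}
Number the columns $1,\dots,N$ and extend the model to all rows in $\ZZ$. For $0\le i\le N$, let $[i,t]$ be the unit square with lower left corner $(i,t)$. We call it the \emph{face} of \emph{strip} $i$ at height $t$. A \emph{dual path} moves between neighboring faces by the following rules.
\begin{itemize}
\item It may step to the right only across a closed vertical bond.
\item It may always step to the left.
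\item It may step up or down unless this crosses an open horizontal bond.
\end{itemize}
Suppose the set reached from the bottom row misses the top row. Following its upper boundary from left to right gives a dual path from strip $0$ to strip $N$. This is the usual contour for oriented percolation \cite{Dur84}.

Let $f_i$ be the largest probability, over the faces of strip $i$, that a dual path leads from that face to strip $N$ within the strips $\ge i$. Then $f_N=1$. By considering the last step out of strip $0$, we see that the probability in the lemma is at most $T\delta_1f_1$. So it is enough to prove
\begin{equation}\label{rec}
f_i\le q^{-6}\delta_{i+1}f_{i+1}\qquad\text{for }1\le i<N.
\end{equation}

Put $j=i+1$. Let $g$ be the largest probability, over the faces of strip $j$, that a dual path leads from that face to strip $N$ within the strips $\ge i$. A self-avoiding dual path counted in $f_i$ first moves vertically in strip $i$, then steps right, and then continues as in the definition of $g$. The expected number of faces that can be reached by vertical moves alone is at most $5/q$. The three parts of the path use different bonds, so the BK inequality \cite[Section 2.3]{Gri} gives
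\begin{equation}\label{bk}
f_i\le(5/q)\,\delta_j\,g.
\end{equation}

To bound $g$ we explore. To \emph{probe} height $s$ means to reveal all the faces that can be reached from $[j,s]$ within the strips $\ge j$. The probe \emph{succeeds} if it reaches strip $N$. Probes have three properties.

First, suppose all earlier probes have failed. A successful path cannot enter a face that they revealed, so it uses only bonds that they did not examine. Hence a new probe succeeds with conditional probability at most $f_j$.

Second, a failed probe reveals a finite set almost surely. Indeed, a dual path in the strips $j,\dots,N-1$ cannot pass through $N+1$ consecutive rows in which all bonds are open, since it would have to step left in each of them.

Third, the heights reached by a probe form an interval. Since steps to the left are always allowed, the probe reveals the face of strip $j$ at every one of these heights.

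Begin by probing the starting face in the definition of $g$. Suppose that all probes so far have failed and that the revealed heights are $a,\dots,b$. Examine the following four bonds:
\begin{itemize}
\item the horizontal bond of strip $i$ in row $b+1$ or $b+2$;
\item the horizontal bond of strip $i$ in row $a$ or $a-1$;
\item the vertical bonds on the right sides of $[i,b+1]$ and $[i,a-1]$.
\end{itemize}
Suppose all four are open. Then a dual path from the starting face that stays in the strips $\ge i$ is confined to the revealed faces and the faces $[i,s]$ with $a-1\le s\le b+1$. It cannot reach strip $N$, and we stop. Otherwise we probe the heights $a-2$, $a-1$, $b+1$ and $b+2$. We stop if one of these succeeds, and repeat if all fail.

The four bonds examined in each round are new, and no probe involves them. So each round ends the exploration with conditional probability at least $q^4$, and the expected number of probes is at most $1+4q^{-4}\le5q^{-4}$. Strip $N$ can be reached only if some probe succeeds. Hence $g\le5q^{-4}f_j$. Together with \eqref{bk} and $q\le1/25$, this proves \eqref{rec}.
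\end{proof}

\subsection{Comparison with the contact process}

Lemma \ref{push} does not give a coupling with percolation. It does compare the probabilities of missing a set, and by duality that is all we need. The use of this weaker order goes back to Holley and Liggett \cite{HL}.

We will need several chains in succession. Consider finitely many rectangles in the rows $0,\dots,T$, each built on a chain. Each has its position $0$ in column $0$, and extends from there to the right or to the left. Rectangles on the same side must have no row in common. Horizontal bonds follow the parity rule of $\ZZ^2$, so no two of them meet. Rectangles on opposite sides share the bonds of column $0$. This is consistent, since every chain begins with $o$. Each point of a rectangle is labeled with a site.

\begin{lemma}\label{compare}
Let $B_T$ be a set of points in row $T$. The probability that the label of some point of $B_T$ is on at time $T$ is at least the probability of an open path from $(0,0)$ to $B_T$.
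\end{lemma}

\begin{proof}
Take the percolation independent of the contact process. Let $B_t$ be the set of points in row $t$ that have an open path to $B_T$, and let $h_t(A)=P(A\cap B_t=\emptyset)$. Let $A_t$ be the set of points in row $t$ whose labels are on at time $t$. We identify the points of a row with their columns.

At most two rectangles contain both row $t$ and row $t+1$. Let $\Phi'$ and $\Phi''$ be the functions $\Phi$ of their chains, with the value 1 for a missing rectangle. A path takes at most one horizontal step in row $t$. So $A$ misses $B_t$ if the vertical bonds above $A\cap B_{t+1}$ are closed, and so are the horizontal bonds of row $t$ that join a column of $A$ to a column of $B_{t+1}$. Therefore
$$h_t(A)\ge E\big[\Phi'(A,B_{t+1})\,\Phi''(A,B_{t+1})\big].$$
On the other hand, Lemma \ref{push} shows that for every fixed $B$
$$P(A_{t+1}\cap B=\emptyset\mid\FF_t)\le\min\big(\Phi'(A_t,B),\Phi''(A_t,B)\big)^2\le\Phi'(A_t,B)\,\Phi''(A_t,B).$$
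Averaging over the law of $B_{t+1}$ gives $E(h_{t+1}(A_{t+1})\mid\FF_t)\le h_t(A_t)$. Hence $P(A_T\cap B_T=\emptyset)\le h_0(A_0)\le P(0\notin B_0)$.
\end{proof}

\section{Upper bound on $\lambda_2$}\label{sec:l2}

Recall that $q=c_1\lambda^2$ and $p=\lambda^2/(8k_0^2)$. Since $\lambda\le1/2$, both $\log(1/q)$ and $\log(1/p)$ are at most $C\log(1/\lambda)$. By Lemmas \ref{count} and \ref{system}, whenever $t_n>0$ there is a connected set $S\ni o$ with $n$ vertices that carries a star system of mass
\begin{equation}\label{mass}
M\ge c\log t_n-Cn\log(1/\lambda).
\end{equation}

\mn
{\bf Step 1. Crossing a rectangle.}

\mn
Take the chain of a set with $n$ vertices and mass $M$. By Lemma \ref{line}, a rectangle of height $T$ built on it satisfies
\begin{equation}\label{vert}
P(\text{no vertical crossing})\le Tq^{-24n}e^{-M/8}.
\end{equation}

A \emph{staircase} is a path that alternates horizontal steps, all in one direction, with upward steps. A given staircase across $W$ columns is open with probability at least $q^{2W}$. Any $W+1$ consecutive rows contain one that goes in a prescribed direction and avoids the highest of these rows. So for a band of $w$ rows
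\begin{equation}\label{horiz}
P(\text{no such staircase is open})\le(1-q^{2W})^{\lfloor w/(W+1)\rfloor}.
\end{equation}
By planarity, a staircase across a rectangle has a point in common with every vertical crossing of that rectangle. All these crossing events are increasing, so the Harris--FKG inequality applies to them.

\mn
{\bf Step 2. Proof of the lower bound in Theorem \ref{time}.}

\mn
Use one rectangle, extending to the right, of height $T=\lfloor\frac12q^{24n}e^{M/8}\rfloor$. Suppose first that $T>4n$. By \eqref{vert} there is a vertical crossing with probability at least $1/2$. The staircase from $(0,0)$ across the rectangle is open with probability at least $q^{8n}$. If both events occur, $(0,0)$ is joined to the top row. Lemma \ref{compare} then gives $P(\tau\ge T)\ge q^{8n}/2$, so
$$E\tau\ge q^{32n}e^{M/8}/8.$$
If $T\le4n$, the right side is at most 1, and the inequality holds because $E\tau\ge1$.

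With \eqref{mass}, this gives $t_n\lambda^{Cn}\le(E\tau)^{1/c}$ for every $n$, where we may take $c\le1$. Increasing $C$, and using $E\tau\ge1$ for $n=1$, we get
$$t_n\lambda^{C(n-1)}\le2^{-(n-1)}(E\tau)^{1/c}.$$
Summing over $n$ gives $Z(\lambda^C)\le2(E\tau)^{1/c}$, which completes the proof of Theorem \ref{time}.

\mn
{\bf Step 3. Going out and coming back to the root.}

\begin{lemma}\label{local}
There is an absolute constant $C_1$ with the following property. Suppose that for every large $n$, some connected set $S\ni o$ with $n$ vertices carries a star system of mass $M\ge C_1n\log(1/\lambda)$. Then $\liminf_{t\to\infty}P(o\in\xi_t)>0$.
\end{lemma}

\begin{proof}
Let $n_i=2^i$ and $w_i=\lceil q^{-50n_i}\rceil$. Choose $i_0\ge1$ so that such a set of size $n_i$ exists for all $i\ge i_0$, and let $\CC_i$ be its chain. The sets need not be nested. By \eqref{horiz}, a band of at least $w_i$ rows and at most $12n_i$ columns has an open staircase in a prescribed direction with probability at least $1-2^{-i}$. By \eqref{vert}, a rectangle on $\CC_i$ with at most $4w_{i+1}$ rows fails to have a vertical crossing with probability at most
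$$8q^{-124n_i}e^{-M/8}\le2^{-i},$$
provided $C_1$ is large.

Given a large integer $T$, we use the sequence of chains
$$(o),\ \CC_{i_0},\ \CC_{i_0+1},\ \dots,\ \CC_I,\ \CC_I,\ \dots,\ \CC_{i_0+1},\ \CC_{i_0},\ (o).$$
Partition the rows $0,\dots,T$ into consecutive bands, one for each pair of neighbors in this sequence. The first and last bands have $w_{i_0}$ rows. A band between $\CC_i$ and $\CC_{i+1}$, in either order, has $w_i$ rows. The middle band takes the remaining rows. Choose $I$ to be the largest index for which the middle band has at least $w_I$ rows. It then has fewer than $2w_I+w_{I+1}\le3w_{I+1}$ rows.

Give each chain in the sequence the rectangle that spans the bands next to it. Place the rectangles alternately to the right and to the left of column 0. Those on the same side have no row in common, and a rectangle on $\CC_i$ has at most $4w_{i+1}$ rows.

Suppose that every rectangle has a vertical crossing, and that every band has an open staircase from the outer side of its earlier rectangle to the outer side of its later one. Each staircase meets the crossing of the earlier rectangle and then that of the later one. The first crossing starts at $(0,0)$ and the last ends at $(0,T)$. So these two points are joined by an open path. By Lemma \ref{compare} and the Harris--FKG inequality,
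$$P(o\in\xi_T)\ge q^{2w_{i_0}}\prod_{i\ge i_0}(1-2^{-i})^6>0.$$
The bound does not depend on $T$. For $T\le t\le T+1$ we have $P(o\in\xi_t)\ge e^{-1}P(o\in\xi_T)$, and the lemma follows.
\end{proof}

\mn
{\bf Step 4. Proofs of Theorems \ref{main} and \ref{sparse}.}

\mn
Since $\lambda_2\le2$, in Theorem \ref{main} we may assume that $\gamma$ exceeds a large absolute constant. Let $\gamma'<\gamma$ be finite and also large, and let $\lambda=(\gamma')^{-c_2}\le1/2$. For every large $n$ we have $\log t_n\ge n\log\gamma'=(n/c_2)\log(1/\lambda)$. If the absolute constant $c_2$ is small, \eqref{mass} shows that Lemma \ref{local} applies. Hence $\lambda_2\le(\gamma')^{-c_2}$. Letting $\gamma'\uparrow\gamma$ proves Theorem \ref{main}.

For Theorem \ref{sparse}, note that $D\ge2$. Let $3/2\le D'<D$ and
$$\lambda=C_2\sqrt{\kappa(\log D')/D'},$$
where $C_2$ is a large absolute constant. If $\lambda>1/2$ then $\lambda_2\le4\lambda$. So suppose $\lambda\le1/2$, in which case $D'\ge4\kappa$.

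For every large $n$ there is a connected set $S\ni o$ with $n$ vertices and total degree at least $D'n$. Let $\partial S$ be the set of its outside neighbors. Sparsity gives $D'n\le2\kappa(n+|\partial S|)$, so $|\partial S|\ge D'n/(4\kappa)$. Make every vertex of $S$ a hub of class 1, assign each vertex of $\partial S$ to one adjacent hub, and discard the hubs with $m_v<2$. Since $\log(1/\lambda)\le\log D'$, the mass satisfies
$$M\ge c_0\lambda^2|\partial S|-Cn\ge\big(\tfrac14c_0C_2^2\log D'-C\big)n\ge C_1n\log(1/\lambda).$$
Lemma \ref{local} gives $\lambda_2\le\lambda$. Letting $D'\uparrow D$ proves Theorem \ref{sparse}.

\section{Critical Galton--Watson trees}\label{sec:gw}

Let $X$ have the offspring distribution, with $EX=1$. The tree conditioned to survive has the following description \cite{Kes}. There is an infinite spine starting at the root. Its vertices have independent numbers of children with the size-biased law $jP(X=j)$, whose mean is $EX^2$. The children that are not on the spine are the roots of independent unconditioned trees. By Theorem \ref{sparse}, it is enough to show that almost surely $D=\infty$ if $EX^2=\infty$, and $D<\infty$ otherwise.

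If $EX^2=\infty$, the average degree of the first $n$ vertices of the spine tends to infinity by the strong law of large numbers. So $D=\infty$.

Now suppose that $\sigma^2=EX(X-1)<\infty$, and put $a=2+2\sigma^2$. Write $X_v$ for the number of children of $v$. For an unconditioned tree, let
$$V=\max_S\sum_{v\in S}(X_v-a),$$
where $S$ is empty or is a connected set containing the root. Then
\begin{equation}\label{rde}
V=(Y-a)^+,\qquad Y=\sum_{i=1}^{X}(1+V_i),
\end{equation}
where the $V_i$ are independent copies of $V$. Recursions of this form occur in the study of parking on trees \cite{CH}.

\begin{lemma}
$EV\le1$.
\end{lemma}

\begin{proof}
Keep each child independently with probability $s<1$. Define $V$ and $Y$ for the thinned tree, and let $\nu(s)=EV$. The variable $V$ is bounded by the total progeny, which has a finite second moment. By \eqref{rde}, $Y=V+a$ when $V>0$. Hence
$$EV^2+2a\nu\le EY^2=sE(1+V)^2+s^2\sigma^2(1+\nu)^2,$$
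and so $2a\nu\le1+2\nu+\sigma^2(1+\nu)^2$. By the choice of $a$, this rules out $\nu(s)=1$.

Couple the thinnings monotonically. Dominated convergence shows that $\nu$ is continuous on $[0,1)$. Since $\nu(0)=0$, it follows that $\nu(s)<1$ for all $s<1$. The unthinned tree is finite almost surely, so letting $s\uparrow1$ and using Fatou's lemma proves the result.
\end{proof}

For the $j$th vertex of the spine, let $H_j$ be its number of children plus the sum of the values $V$ of the unconditioned trees attached to it. The $H_j$ are independent and identically distributed, with mean at most $2EX^2$. A connected set $S\ni o$ with $n$ vertices meets the spine in an initial segment of at most $n$ vertices. Therefore
$$\sum_{v\in S}\deg v\le n+\sum_{v\in S}X_v\le(1+a)n+\sum_{j=1}^nH_j.$$
The strong law gives $D\le1+a+2EX^2$ almost surely. This proves Theorem \ref{kesten}.

\end{document}
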